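\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\fa}{\mathfrak a}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\QQ}{\mathfrak Q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{N\'eron desingularization for complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Noetherian algebra over a quasi-excellent ring is locally complete intersection if and only if it is a filtered inductive limit of complete intersection algebras of finite type, and these can be taken flat when the algebra is flat. Over an arbitrary Noetherian base this is false.
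\end{abstract}

\maketitle

\section*{Introduction}

Let $u:A\to B$ be a morphism of Noetherian rings and let $H_n(A,B,-)$ be its Andr\'e--Quillen homology. The morphism $u$ is regular exactly when $H_1(A,B,-)=0$, and the structure of such morphisms is known.

\begin{Theorem}[General N\'eron Desingularization, Popescu \cite{P1}; see also \cite{An2}, \cite{Sw}, \cite{Sp}]\label{gnd}
If $u$ is regular, then $B$ is a filtered inductive limit of smooth $A$-algebras.
\end{Theorem}

The next condition, $H_2(A,B,-)=0$, characterizes the {\em locally complete intersection} (shortly {\em lci}) morphisms of Avramov \cite{Av}. A flat morphism is lci if and only if its fibers are lci rings, and for $A$ regular, $u$ is lci if and only if $B$ is an lci ring. Call {\em complete intersection $A$-algebra} an algebra $A[X_1,\ldots,X_n]/(f)$ with $f$ a regular sequence. Since homology commutes with filtered inductive limits, a Noetherian limit of such algebras is lci over $A$.

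\begin{Question}\label{q}
Suppose that $u$ is lci. Is $B$ a filtered inductive limit of complete intersection $A$-algebras? If $u$ is also flat, can these algebras be chosen flat, so that $u$ is ind-syntomic?
\end{Question}

Popescu asks the corresponding question for valuation rings in \cite{P4} and answers it in several cases in \cite{P3}, \cite{P5}. For Noetherian rings we do not know where it was first raised. Apart from morphisms essentially of finite type, we know positive answers to its first part

i) if $u$ is regular, by Theorem \ref{gnd},

ii) if $u$ is a regular morphism followed by a surjection, as a consequence of i); this covers complete local complete intersections over $\mathbf Z$,

iii) if $A=\mathbf Z$ and $B$ is a regular local ring, by Popescu's answer \cite{P2} to a question of Swan.

\noindent The general case does not reduce to ii), because Heitmann and Jorgensen \cite{HJ} found a local complete intersection which is not a quotient of a regular local ring. Limits of derived complete intersections appear in the work of Tang \cite{T}, but there the defining sequences need not be regular.

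Here we answer both parts of Question \ref{q} positively when $A$ is quasi-excellent, with no condition on the Noetherian ring $B$ (see Theorem \ref{main}). The limit maps can be chosen lci too, and Theorem \ref{crit} says exactly when this is possible over any Noetherian base. Some condition is needed: in general both parts have a negative answer (see Example \ref{ex}, built on an example of Gabber \cite{G}). For $A=\mathbf Z$ we obtain that every Noetherian lci ring is a limit of complete intersections of finite type over $\mathbf Z$ (see Corollary \ref{abs}). The appendix applies this to flat algebras with arbitrary singularities.

We start from the idea of \cite{P2}. There the map $\mathbf Z\to B$ is not regular, so smooth algebras are replaced by hypersurfaces in them. These are found first modulo a power $d^3$ of an element of the Jacobian ideal, then lifted by equations $g-d^3Z$ with a new variable $Z$, and finally corrected to an exact solution. Proposition \ref{local} follows these steps for any number of equations, the Jacobian criterion being replaced by linear independence in the conormal module of $B$. The induction on the bad locus is the one of \cite{P1}, and the correction step goes back to the Newton lemmas of Tougeron and Elkik \cite{El}. The passage from local to global (Lemmas \ref{pert} and \ref{denom}) seems to be new. Theorem \ref{gnd} is not used in the proofs of Theorems \ref{crit} and \ref{main}, and it comes out as a special case (see Remark \ref{rem}).

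\section{Independent systems of equations}

A {\em Cohen factorization} of a local morphism $A\to B$ is a factorization $A\to Q\to \hat B$ in which $Q$ is a complete local ring, flat over $A$ with regular closed fiber, and $Q\to \hat B$ is surjective. It always exists \cite[(1.1)]{AFH}. We write $k(\qq)$ for the residue field at a prime $\qq$. Besides the Jacobi--Zariski sequence, localization and flat base change (see \cite{An}), we need the following results.

\begin{Theorem}[Avramov {\cite[(1.2), (1.8), (3.3)]{Av}}, Briggs--Iyengar {\cite[Theorem A]{BI}}]\label{av}
Let $u:A\to B$ be a morphism of Noetherian rings.
\begin{enumerate}
\item For $\qq\in\Spec B$ we have $H_2(A,B,k(\qq))=0$ if and only if in some, equivalently in every, Cohen factorization of $A_{\qq\cap A}\to B_\qq$ the kernel of the surjection is generated by a regular sequence. Then $H_n(A,B,k(\qq))=0$ for all $n\geq 2$, and $u$ is called {\em complete intersection at $\qq$}.
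\item This holds at every $\qq$ if and only if $H_2(A,B,-)=0$, and then $H_n(A,B,-)=0$ for all $n\geq 2$.
\item If $u$ is locally of finite flat dimension (for example, if $u$ is flat or $A$ is regular) and $H_3(A,B,-)=0$, then $u$ is lci.
\end{enumerate}
\end{Theorem}

From now on, unless stated otherwise, $u:A\to B$ is an lci morphism of nonzero Noetherian rings. Fix a surjection $P\to B$ from a polynomial $A$-algebra such that each element of $B$ is the image of infinitely many variables. Let $I$ be its kernel and $N=I/I^2$. Thus
\begin{equation}\label{h1}
H_1(A,B,M)=\Ker (N\otimes_BM\to \Omega_{P/A}\otimes_PM)
\end{equation}
for every $B$-module $M$. The preimage in $P$ of a prime $\qq$ of $B$ is always denoted by $\QQ$.

A {\em system} is a finite column $f=(f_1,\ldots,f_r)^t$ of elements of $I$. We write $(f)$ for the ideal it generates and $[f]$ for the column of its classes in $N$. We say that $f$ is {\em independent at $\qq$} if these classes are linearly independent in $N\otimes_Bk(\qq)=I_\QQ/\QQ I_\QQ$. Let $U(f)\subset \Spec B$ be the set of all such $\qq$.

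By {\em new variables} we mean distinct variables of $P$ which are mapped to $0$ in $B$ and do not occur in the finitely many polynomials under consideration. Note that for any variable $Z$ the derivation $\partial/\partial Z$ induces a $B$-linear form on $N$.

\begin{Lemma}\label{kos}
\begin{enumerate}
\item $N$ is a flat $B$-module, and each $U(f)$ is stable under generization.
\item Let $f$ be a system and $\rho$ a finite matrix over $P$ with $\rho f=0$. Then there exist a system $g$ and a matrix $a$ over $P$ such that $f=ag$ and each row of $\rho a$ has the form $g^t\omega$ for an alternating matrix $\omega$ over $P$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Extend $f$ to a generating family $(g_j)_j$ of $I$, with $g_j=f_j$ for $1\leq j\leq r$. Let $F$ be the free $P$-module with basis $(e_j)_j$, let $\mathcal R$ be the kernel of $F\to I$, $e_j\mapsto g_j$, and let $\mathcal R_0\subset \mathcal R$ be generated by the elements $g_je_l-g_le_j$. By \cite{LS} and \cite[Chapter XV]{An} we have
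$$H_2(A,B,M)\cong\Ker(\mathcal R/\mathcal R_0\otimes_BM\to F\otimes_PM)$$
for every $B$-module $M$. So $\mathcal R/\mathcal R_0\to F/IF$ is a pure injection, and its cokernel $N$ is flat.

Elements of a flat module over a local ring which are linearly independent modulo the maximal ideal are linearly independent \cite[Theorem 7.10]{M}. Applying this over $B_\qq/\qq'B_\qq$ for $\qq'\subset\qq$ we get the second part of (1).

View the rows of $\rho$ as elements $\rho_i=\sum_{j\leq r}\rho_{ij}e_j$ of $\mathcal R$. The linear equations $\sum_{j\leq r}\rho_{ij}\tau_j=\rho_i$ have the solution $\tau_j=e_j$ in $F/IF$. By purity they have a solution in $\mathcal R/\mathcal R_0$ (see \cite[Theorem 7.13]{M}), which we lift to elements $\tau_j\in\mathcal R$. Then $a_j=e_j-\tau_j$ is mapped to $f_j$, and $\sum_j\rho_{ij}a_j\in \mathcal R_0$ for all $i$. Take the $a_j$ as the rows of $a$ and keep in $g$ only the finitely many generators involved.
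\end{proof}

\begin{Lemma}\label{ind}
Let $f$ be a system, $P_0\subset P$ a polynomial subalgebra in finitely many of the variables which contains $f$, and $C=P_0/(f)$. Then $\qq\in U(f)$ if and only if $f$ is a regular sequence in $(P_0)_{\QQ\cap P_0}$ and $C\to B$ is complete intersection at $\qq$.
\end{Lemma}

\begin{proof}
Set $k=k(\qq)$. We have $H_n(P_0,B,k)\cong H_n(A,B,k)=0$ for $n\geq 2$, and $H_1(P_0,B,k)$ embeds in $H_1(P,B,k)=N\otimes_Bk$. So the Jacobi--Zariski sequence of $P_0\to C\to B$ gives $H_3(C,B,k)\cong H_2(P_0,C,k)$ and an exact sequence
$$0\to H_2(C,B,k)\to (f)P_0\otimes_{P_0}k\to N\otimes_Bk.$$
Thus $\qq\in U(f)$ if and only if $H_2(C,B,k)=0$ and $f$ generates its ideal minimally at $\QQ\cap P_0$. In this case $H_2(P_0,C,k)=0$ by Theorem \ref{av}(1), so the minimal generators $f$ form a regular sequence \cite[(1.6)]{Av}. Conversely, a regular sequence generates its ideal minimally.
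\end{proof}

So our task is to put a given system inside the ideal of a system which is independent everywhere. We do this under two conditions, which are checked in Section \ref{sqe} for $A$ quasi-excellent.

\begin{enumerate}
\item[(O)] $U(f)$ is open for every system $f$.
\item[(S)] For every $\qq\in\Spec B$ and every discrete valuation ring $(V,(\pi))$ which is a finite $\widehat{B_\qq}$-algebra, $\bigcap_n\pi^n(N\otimes_BV)=0$.
\end{enumerate}

\section{The local case}

Fix $\qq\in\Spec B$ and set $\pp=\qq\cap A$. Choose variables $X_1,\ldots,X_d$ of $P$ whose images generate $\qq$, and let
$$\fa=(\pp,X_1,\ldots,X_d)P_\QQ.$$
This ideal is finitely generated and $\QQ P_\QQ=\fa+I_\QQ$. In this section ideals of the form $(g)$ are taken in $P_\QQ$.

\begin{Lemma}\label{gen}
There exists a family $\mathbf g$ of elements of $I$, in general infinite, which induces a basis of $N\otimes_Bk(\qq)$ and satisfies $I_\QQ=(\mathbf g)+\fa^nI_\QQ$ for all $n\geq 1$.
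\end{Lemma}

\begin{proof}
The ring $(R,\mm)=P_\QQ/\fa$ is the localization at a prime ideal of a polynomial ring over $k(\pp)$. We claim that $\mm$ is generated by a family which is linearly independent in $\mm/\mm^2$.

Well-order the variables $Y_\alpha$, and let $(R_\alpha,\mm_\alpha,k_\alpha)$ be the corresponding localization of $k(\pp)[Y_\beta:\beta<\alpha]$. If the residue class of $Y_\alpha$ is algebraic over $k_\alpha$, lift its minimal polynomial to a monic $\mu_\alpha\in R_\alpha[Y_\alpha]$ and set $R'=R_{\alpha+1}/(\mu_\alpha)$. Otherwise set $R'=R_{\alpha+1}$. In both cases $R'$ is flat over $R_\alpha$ with maximal ideal $\mm_\alpha R'$, so its cotangent space is $\mm_\alpha/\mm_\alpha^2\otimes_{k_\alpha} k_{\alpha+1}$. In the first case $\mu_\alpha\notin\mm_{\alpha+1}^2$, because it is a uniformizer of $R_{\alpha+1}/\mm_\alpha R_{\alpha+1}$. By transfinite induction the $\mu_\beta$ with $\beta<\alpha$ generate $\mm_\alpha$ and are linearly independent modulo $\mm_\alpha^2$; both properties pass to the union at a limit ordinal. This proves the claim.

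Since $\QQ P_\QQ=\fa+I_\QQ$, the $\mu_\alpha$ lift, up to units, to elements of $I$. These lifts are linearly independent in $I_\QQ/\QQ I_\QQ$, because their images in $\mm/\mm^2$ are so. Complete them to a family $\mathbf g$ inducing a basis. Then $\QQ P_\QQ=\fa+(\mathbf g)$, and so
$$I_\QQ=(\mathbf g)+\QQ I_\QQ=(\mathbf g)+\fa I_\QQ.$$
It remains to iterate this equality.
\end{proof}

For a matrix $a$ with $r$ rows let $\Delta(a)$ be the ideal generated by its $r\times r$-minors.

\begin{Lemma}\label{min}
Assume {\em (S)}, and let $f$ be a system of $r$ elements which is independent at all primes strictly contained in $\qq$. Then there exist $c\geq 1$, a system $g$ independent at $\qq$ and a matrix $a$ over $P_\QQ$ such that
$$f\equiv ag \ \mbox{ modulo } \fa^{2c+2}I_\QQ \qquad\mbox{and}\qquad \fa^c\subset \Delta(a)+(g)+\fa^{c+1}.$$
\end{Lemma}

\begin{proof}
By Lemma \ref{gen}, for each $n$ we have $f\equiv a_n\mathbf g$ modulo $\fa^nI_\QQ$ for some matrix $a_n$ over $P_\QQ$ with finitely many nonzero columns. As $N$ is flat, $\mathbf g$ induces a basis of $N_\qq/\qq^nN_\qq$ over $B_\qq/\qq^nB_\qq$. So the image of $a_n$ over this ring is uniquely determined, and the $a_n$ converge to a matrix $\hat a$ over $\widehat{B_\qq}$.

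We show that $\Delta(\hat a)$ contains a power of $\qq$. Otherwise it lies in a prime $\mathfrak r$ with $\dim \widehat{B_\qq}/\mathfrak r=1$. The normalization $V$ of $\widehat{B_\qq}/\mathfrak r$ is a discrete valuation ring, finite over $\widehat{B_\qq}$. Over $V$ the matrix $\hat a$ has rank $<r$, so $\lambda\hat a=0$ for a nonzero row $\lambda\in V^r$. Then
$$\lambda[f]\equiv\lambda a_n[\mathbf g]\equiv 0 \ \mbox{ modulo } \qq^n(N\otimes_BV)$$
for all $n$, and (S) gives $\lambda[f]=0$. Hence $f$ is not independent at the prime $\Ker(B\to V)$. This prime is strictly contained in $\qq$ because $\qq V\neq 0$, a contradiction.

Choose $c$ with $\qq^c\widehat{B_\qq}\subset\Delta(\hat a)$ and set $n=2c+2$. Reducing modulo $\qq^n$ and using Lemma \ref{gen} we get
$$\fa^c\subset \Delta(a_n)+I_\QQ+\fa^n=\Delta(a_n)+(\mathbf g)+\fa^n.$$
Since $\fa^c$ is finitely generated, a finite subfamily $g$ of $\mathbf g$ is enough here. We take it large enough to account for all nonzero columns of $a_n$, and let $a$ be the corresponding submatrix of $a_n$.
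\end{proof}

\begin{Proposition}\label{local}
Under the hypotheses of Lemma \ref{min}, there exist a system $f'$ independent at $\qq$, an element $s\in P\setminus\QQ$ and a matrix $\alpha$ over $P$ such that $sf=\alpha f'$.
\end{Proposition}

\begin{proof}
Take $c,g,a$ as in Lemma \ref{min}, and let $m_1,\ldots,m_l$ generate $\fa^{c+1}$. Then
$$f=ag+\sum_{j=1}^l m_je_j$$
for some columns $e_j$ with entries in $\fa^{c+1}I_\QQ$. Let $Z_1,\ldots,Z_l$ be columns of new variables, of the same length as $g$, and set
$$g'=g-\sum_{j=1}^lm_jZ_j.$$
We have $\fa^c\subset\Delta(a)+(g')+\fa^{c+1}$, so $\fa^c\subset \Delta(a)+(g')$ by Nakayama's Lemma. Hence the entries of $e_j$ lie in $\Delta(a)\fa I_\QQ+(g')$. By Cramer's rule $\Delta(a)$ kills the cokernel of $a$. Thus $e_j\equiv ae_j'$ modulo $(g')$ for some columns $e'_j$ with entries in $\fa I_\QQ$, and
$$f\equiv\sum_{j=1}^l m_j\,a\,(Z_j+e_j')\ \mbox{ modulo } (g').$$
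So $f$ lies in the ideal generated by $f'=(g',Z_1+e'_1,\ldots,Z_l+e'_l)$.

Modulo $\QQ I_\QQ$ the family $f'$ coincides with $(g,Z_1,\ldots,Z_l)$. The latter is independent at $\qq$: the partial derivatives in the new variables show that a linear relation can involve only $g$. We finish by clearing denominators.
\end{proof}

\section{From local to global}

The system $f'$ just found has two defects. Its ideal contains $f$ only after inverting $s$, and it may be dependent at primes where $f$ was independent. Both are removed by the following perturbation. Write $D(s)=\{\qq\in\Spec B: s\notin\QQ\}$.

\begin{Lemma}\label{pert}
Let $f,g$ be systems with $f=ag$ for a matrix $a$ over $P$, and let $s\in P$. Then there exists a system $\eta$ such that $a\eta=0$ and
$$U(g+s\eta)\supset U(g)\cup\bigl(U(f)\cap D(s)\bigr).$$
\end{Lemma}

\begin{proof}
The data are defined over a polynomial subalgebra $P_0$ in finitely many of the variables. Let $v$ be a matrix whose columns generate the kernel of $a$ over the Noetherian ring $P_0$. Set $\eta=vZ$, where $Z$ is a column of new variables.

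Let $\lambda$ be a row over $k(\qq)$ with $\lambda[g]+s\lambda v[Z]=0$ in $N\otimes_Bk(\qq)$. The partial derivatives in $Z$ give $s\lambda v=0$, and so $\lambda[g]=0$. If $\qq\in U(g)$ we get $\lambda=0$.

Suppose that $\qq\in U(f)\cap D(s)$. Then $\lambda v=0$, and the rows of $a$ are linearly independent over $k(\qq)$ because $[f]=a[g]$. So $a$ is a split surjection over $(P_0)_{\QQ\cap P_0}$, and the columns of $v$ still generate its kernel over $k(\qq)$. It follows that $\lambda=\mu a$ for some row $\mu$. Now $\mu[f]=\lambda[g]=0$, hence $\mu=0$ and $\lambda=0$.
\end{proof}

\begin{Lemma}\label{denom}
Let $f,f'$ be systems with $sf=\alpha f'$ for some $s\in P$ and some matrix $\alpha$ over $P$. Then there exists a system $h$ such that
$$(f)\subset (h) \mbox{ in } P\qquad\mbox{and}\qquad U(h)\supset U(f)\cup\bigl(U(f')\cap D(s)\bigr).$$
\end{Lemma}

\begin{proof}
Apply Lemma \ref{kos}(2) to the system formed by $f$ and $f'$ and to the relations $sf-\alpha f'=0$. We get a system $g$, matrices $a,b$ and alternating matrices $\omega_i$ such that
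$$f=bg,\qquad f'=ag,\qquad sb_i-\alpha_ia=g^t\omega_i,$$
where $b_i,\alpha_i$ are the rows of $b,\alpha$. Lemma \ref{pert} applied to $f'=ag$ gives $\eta$ with $a\eta=0$ such that $g'=g+s\eta$ is independent on $U(f')\cap D(s)$.

Set $b'_i=b_i+\eta^t\omega_i$. We have $sb_i\eta=g^t\omega_i\eta$ because $a\eta=0$. Since $\omega_i$ is alternating, it follows that
$$b_i'g'=f_i+g^t\omega_i\eta+\eta^t\omega_ig+s\,\eta^t\omega_i\eta=f_i.$$
Thus $f=b'g'$ holds in $P$. Apply Lemma \ref{pert} to this equality, with $1$ in place of $s$. We get $h=g'+\eta'$ with $f=b'h$ and $U(h)\supset U(g')\cup U(f)$.
\end{proof}

\begin{Proposition}\label{global}
Assume {\em (O)} and {\em (S)}. Then for every system $f_0$ there exists a system $f$ with $(f_0)\subset(f)$ in $P$ and $U(f)=\Spec B$.
\end{Proposition}

\begin{proof}
Among the systems $f$ with $(f_0)\subset (f)$ choose one for which the open set $U(f)$ is maximal. Suppose that $U(f)\neq\Spec B$, and let $\qq$ be a minimal element of its complement. Proposition \ref{local} gives $sf=\alpha f'$ with $\qq\in U(f')\cap D(s)$. Then Lemma \ref{denom} gives a system $h$ with $(f)\subset(h)$ and $U(h)\supset U(f)\cup\{\qq\}$, against the choice of $f$.
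\end{proof}

\section{Quasi-excellent base rings}\label{sqe}

Recall that $A$ is {\em quasi-excellent} if the maps $A_\pp\to\widehat{A_\pp}$ are regular and every $A$-algebra of finite type has open regular locus. The second property gives (O) and the first gives (S).

\begin{Proposition}\label{pO}
If $A$ is quasi-excellent, then {\em (O)} holds.
\end{Proposition}

\begin{proof}
Let $\qq\in U(f)$. By Lemma \ref{kos}(1) and Nagata's topological criterion \cite[Theorem 24.2]{M}, it is enough to show that $U(f)$ contains a nonempty open subset of $V(\qq)$. Take $C=P_0/(f)$ as in Lemma \ref{ind}. For $f$ to be a regular sequence is an open condition on $\Spec C$. So we need only show that $C\to B$ is complete intersection on a nonempty open subset of $V(\qq)$.

Set $\bar B=B/\qq$. Let $R$ be one of the rings $A$, $C$, and $\bar R$ its image in $\bar B$. Let $G_R$ be the cone of the composite map of cotangent complexes
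$$L_{B/R}\otimes^{\mathbf L}_B\bar B\to L_{\bar B/R}\to L_{\bar B/\bar R}.$$
The two maps have the cones $L_{\bar B/B}$ and $L_{\bar R/R}\otimes^{\mathbf L}_{\bar R}\bar B[1]$, which come from surjections of Noetherian rings. Hence the modules $H_n(G_R)$ are finitely generated, and zero for $n<0$.

Choose $0\neq t_R\in\bar R$ such that $\bar R_{t_R}$ is regular. Then choose a nonzero multiple $t\in\bar B$ of $t_At_C$ such that $H_n(G_R)_t$ is free for $n\leq 3$ and for both $R$. For every $\bar B_t$-module $M$ we have $H_3(G_R\otimes^{\mathbf L}M)=H_3(G_R)\otimes M$, and so an exact sequence
\begin{multline*}
H_3(R,B,M)\to H_3(\bar R,\bar B,M)\to H_3(G_R)\otimes M\\
\to H_2(R,B,M)\to H_2(\bar R,\bar B,M).
\end{multline*}
Take first $M=k(\qq)$. The second term is the homology of a field extension, which vanishes in degrees $\geq2$. The fourth term vanishes because $R\to B$ is complete intersection at $\qq$. So the free module $H_3(G_R)_t$ is zero, and the middle term vanishes for all $M$.

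For $R=A$ the first term vanishes as well, hence $H_3(\bar A_{t_A},\bar B_t,-)=0$. By Theorem \ref{av}(3) the map $\bar A_{t_A}\to \bar B_t$ is lci, that is, $\bar B_t$ is an lci ring. As $\bar C_{t_C}$ is regular, $\bar C_{t_C}\to\bar B_t$ is lci too. So for $R=C$ the last term vanishes, and $H_2(C,B,M)=0$ for all $\bar B_t$-modules $M$, in particular for the residue fields of $\bar B_t$.
\end{proof}

The next two lemmas are known (see \cite[Section 5]{Av} and the proof of Nagata's Jacobian criterion in \cite[Section 30]{M}). We include their short proofs.

\begin{Lemma}\label{coh}
Let $A\to B$ be any local morphism of Noetherian local rings with $A$ quasi-excellent. Then it has a Cohen factorization $A\to Q\to\hat B$ with $A\to Q$ lci. If $A\to B$ is lci, then so is $B\to\hat B$.
\end{Lemma}

\begin{proof}
Write $\hat A=R/J$ with $R$ a complete regular local ring, and take a Cohen factorization $R\to R'\to\hat B$. Then $R'$ is regular, so $R\to R'$ is flat and lci. By base change the same holds for $\hat A\to Q=R'/JR'$. Since $A\to\hat A$ is regular, $A\to Q\to \hat B$ is the required factorization.

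If $A\to B$ is lci, then $Q\to\hat B$ is lci by Theorem \ref{av}(1), and so $A\to \hat B$ is lci. The Jacobi--Zariski sequence gives $H_3(B,\hat B,-)=0$, and Theorem \ref{av}(3) applies.
\end{proof}

\begin{Lemma}\label{der}
Let $S=k[[x_1,\ldots,x_n]]$ with $k$ a field of characteristic $p>0$, let $F=\Fr S$, and let $K$ be an extension field of $F$. Then the $K$-linear forms on $\Omega_{F/\mathbf F_p}\otimes_FK$ induced by the derivations $S\to S$ have no common nonzero zero.
\end{Lemma}

\begin{proof}
Let $\mathcal B$ be a $p$-basis of $k$. For a finite subset $T\subset\mathcal B$ set $S_T=k^p(\mathcal B\setminus T)[[x_1^p,\ldots,x_n^p]]$ and $F_T=\Fr S_T$. The ring $S$ is finite over the normal ring $S_T$, so $S\cap F_T=S_T$. We have $\bigcap_TS_T=S^p$, and every element of $F$ is a fraction with denominator in $S^p$. Hence $\bigcap_TF_T=F^p$.

A nonzero element of $\Omega_{F/\mathbf F_p}\otimes_FK$ has the form $\sum_{i=1}^m c_i\,dy_i$ with $c_1\neq 0$ and $y_1,\ldots,y_m\in F$ $p$-independent. Choose $T$ such that the $F_T$-span of the monomials $y^\nu$, $0\leq\nu_i<p$, has maximal dimension, and choose a basis among these monomials. It remains a basis of their span over $F_{T'}$ for all $T'\supset T$. So the coordinates of each $y^\nu$ lie in $\bigcap_{T'}F_{T'}=F^p$, which forces all $y^\nu$ to belong to the basis.

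Thus there is an $F_T$-derivation $D$ of $F$ with $Dy_1=1$ and $Dy_i=0$ for $i>1$. A nonzero multiple of $D$ maps the finite $S_T$-module $S$ into $S$.
\end{proof}

\begin{Proposition}\label{pS}
If $A$ is quasi-excellent, then {\em (S)} holds.
\end{Proposition}

\begin{proof}
Let $\qq$, $V$, $\pi$ be as in (S) and $K=\Fr V$. Call a $V$-module $M$ {\em reduced} if $\Hom_V(K,M)=0$. As $N\otimes_BV$ is torsion free, $\bigcap_n\pi^n(N\otimes_BV)$ is a $K$-vector space. It is mapped to zero in the free module $\Omega_{P/A}\otimes_PV$. By \eqref{h1} it is therefore enough to show that $H_1(A,B,V)$ is reduced. For this we may replace $A$, $B$ by $A_{\qq\cap A}$, $B_\qq$.

The ring $V$ is complete, so $\Hom_V(K,-)$ and $\Ext^1_V(K,-)$ vanish on finitely generated modules. Hence, for a map $M\to M'$ with finitely generated kernel, $M$ is reduced if $M'$ is so. The converse holds if the cokernel is also finitely generated.

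Let $\bar A$ be the image of $\hat A$ in $V$. By Cohen's theorem \cite[Theorem 29.4]{M} it is finite over a complete regular local subring $S$. Consider the maps
\begin{multline*}
H_1(A,B,V)\to H_1(A,\hat B,V)\to H_1(\hat A,\hat B,V)\\
\to H_1(\hat A,V,V)\to H_1(\bar A,V,V)\leftarrow H_1(S,V,V).
\end{multline*}
The first is injective because $H_2(B,\hat B,V)=0$ by Lemma \ref{coh}, and the second because $H_1(A,\hat A,V)=0$. The kernels of the third and the fourth are quotients of $H_2(\hat B,V,V)$ and $H_1(\hat A,\bar A,V)$. These are finitely generated, since $\hat B\to V$ and $\hat A\to\bar A$ are finite. Likewise the last map has finitely generated kernel and cokernel, since $S\to\bar A$ is finite. So it is enough to show that $H=H_1(S,V,V)$ is reduced.

The rings $S$ and $V$ are regular, hence $H_2(S,V,K/V)=0$. Thus $H$ embeds in $H_1(S,V,K)=H_1(F,K,K)$, where $F=\Fr S$. If $K$ has characteristic zero we get $H=0$.

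If $K$ has characteristic $p>0$, then $S$ is a power series ring over a field. The connecting map $H_1(F,K,K)\to\Omega_{F/\mathbf F_p}\otimes_FK$ is injective because $K$ is separable over $\mathbf F_p$, and its restriction to $H$ factors through $\Omega_{S/\mathbf F_p}\otimes_SV$. So the linear forms of Lemma \ref{der} take values in $V$ on $H$, and they embed $H$ in a product of copies of $V$. Such a product is reduced.
\end{proof}

\section{Filtered inductive limits of complete intersections}

As usual (see \cite[Lemma 1.5]{Sw}), an $A$-algebra $B$ is a filtered inductive limit of algebras from a given class of finite type $A$-algebras if and only if each $A$-morphism $E\to B$ with $E$ of finite type factors through an algebra of this class.

\begin{Lemma}\label{shr}
Let $A\to C\to B$ be any morphisms of Noetherian rings such that $C$ is of finite type over $A$ and $C\to B$ is lci.
\begin{enumerate}
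\item Let $W\subset\Spec C$ be an open set containing the image of $\Spec B$, with complement $V(h_1,\ldots,h_m)$. Then $C'=C[T_1,\ldots,T_m]/(1-\sum_ih_iT_i)$ is smooth over $C$, its spectrum is mapped into $W$, and $C\to B$ extends to an lci morphism $C'\to B$.
\item If $B$ is flat over $A$, then the flat locus of $C$ over $A$ is such an open set.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Each $C'_{h_i}$ is a polynomial ring over $C_{h_i}$, and the $h_i$ generate the unit ideal in $C'$ and in $B$. This gives the first two assertions and a $C$-morphism $C'\to B$. It is lci by the exact sequence $H_2(C,B,-)\to H_2(C',B,-)\to H_1(C,C',-)$.

(2) The flat locus is open by \cite[Theorem 24.3]{M}. Let $\qq\in\Spec B$, $k=k(\qq\cap A)$, and take a Cohen factorization $C_{\qq\cap C}\to Q\to \widehat{B_\qq}=Q/(\theta_1,\ldots,\theta_n)$ with $\theta$ a regular sequence. The $Q$-modules $M_i=\Tor_1^A(k,Q/(\theta_1,\ldots,\theta_i))$ are finitely generated, $M_n=0$, and $M_{i-1}/\theta_iM_{i-1}$ embeds in $M_i$. By Nakayama's Lemma $M_0=0$. So $Q$ is flat over $A$ by the local criterion \cite[Theorem 22.3]{M}, and $C_{\qq\cap C}$ is flat over $A$ because $Q$ is faithfully flat over it.
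\end{proof}

\begin{Theorem}\label{crit}
For an lci morphism $u:A\to B$ of Noetherian rings the following are equivalent:
\begin{enumerate}
\item $B$ is a filtered inductive limit of complete intersection $A$-algebras $C_i$ such that all maps $C_i\to B$ are lci,
\item the map $H_1(A,B,\prod_jM_j)\to\prod_jH_1(A,B,M_j)$ is injective for every family $(M_j)_j$ of $B$-modules,
\item the conditions {\em (O)} and {\em (S)} hold.
\end{enumerate}
If they hold and $u$ is flat, then the $C_i$ can be chosen flat over $A$.
\end{Theorem}

\begin{proof}
$(1)\Rightarrow(2)$. Since $H_2(C_i,B,-)=0$, the functor $H_1(A,B,-)$ is the filtered union of its subfunctors $H_1(A,C_i,-)$. Each of these is the kernel of a finite Jacobian matrix, so it commutes with products.

$(2)\Rightarrow(3)$. As $\Omega_{P/A}$ is free, \eqref{h1} shows that (2) is the injectivity of the maps $N\otimes\prod_jM_j\to\prod_j(N\otimes M_j)$. In other words, $N$ is a Mittag-Leffler module in the sense of \cite{RG}. Since $N$ is flat, we get injections
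$$N\otimes V\to N\otimes\prod_nV/\pi^nV\to\prod_n(N\otimes V/\pi^nV),$$
which proves (S).

Suppose that some $U(f)$ is not open. By Lemma \ref{kos}(1) and Nagata's criterion, some $\qq\in U(f)$ is an intersection of primes $\qq_j\notin U(f)$. Choose nonzero rows $\lambda_j$ over $k(\qq_j)$ with $\lambda_j[f]=0$. Together they form a unimodular row $\lambda$ over $\Pi=\prod_jk(\qq_j)$, and $\lambda[f]=0$ in $N\otimes\Pi$ by the injectivity above. The domain $B/\qq$ embeds in $\Pi$, so $\Pi$ has a prime lying over $\qq$. Over its residue field $\lambda$ is a nontrivial relation on $[f]$, contradicting $\qq\in U(f)$.

$(3)\Rightarrow(1)$. Let $E=A[Y]/(f_0)\to B$ be an $A$-morphism with $E$ of finite type. We may identify the $Y$ with distinct variables of $P$ having the same images in $B$, and then $f_0$ is a system. Take $f$ as in Proposition \ref{global}, and $P_0\supset A[Y]$ so large that $f$ lies in $P_0$ and $(f_0)\subset(f)$ holds there. Then $E\to B$ factors through $C=P_0/(f)$.

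By Lemma \ref{ind} the map $C\to B$ is lci, and the image of $\Spec B$ lies in the open set $W\subset\Spec C$ where $f$ is locally a regular sequence. If $u$ is flat, we intersect $W$ with the flat locus, using Lemma \ref{shr}(2). Take $C'$ as in Lemma \ref{shr}(1). Then $C'\to B$ is lci, and $C'$ is flat over $A$ if $u$ is flat.

Finally, $C'$ is defined in $P_0[T]$ by $f_1,\ldots,f_r$ and a lift of $1-\sum_ih_iT_i$, and these $r+1$ elements form a regular sequence at every prime containing them. An ideal of grade $r+1$ with $r+1$ generators is generated by a regular sequence \cite[Theorem 125]{K}. So $C'$ is a complete intersection $A$-algebra.
\end{proof}

We can now answer Question \ref{q}.

\begin{Theorem}\label{main}
Let $A$ be a quasi-excellent ring and $B$ a Noetherian $A$-algebra.
\begin{enumerate}
\item $A\to B$ is lci if and only if $B$ is a filtered inductive limit of complete intersection $A$-algebras.
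\item $A\to B$ is flat with locally complete intersection fibers if and only if $B$ is a filtered inductive limit of flat complete intersection $A$-algebras.
\end{enumerate}
In both cases the limit maps can be chosen lci.
\end{Theorem}

\begin{proof}
Flatness and the vanishing of $H_2$ pass to filtered inductive limits. The converse implications follow from Propositions \ref{pO}, \ref{pS} and Theorem \ref{crit}.
\end{proof}

\begin{Remark}\label{rem}
If $u$ is regular, with $A$ any Noetherian ring, then Theorem \ref{crit}(2) holds trivially. Moreover $H_1(A,C_i,k(\qq))\subset H_1(A,B,k(\qq))=0$, so $C_i$ is smooth over $A$ along the image of $\Spec B$. Using Lemma \ref{shr}(1) we recover Theorem \ref{gnd}. This argument does not need Section \ref{sqe}, and it treats separable and inseparable residue field extensions alike.
\end{Remark}

Gabber \cite{G} showed that the completion of a non-excellent local ring of dimension one and residue characteristic zero is not a filtered inductive limit of flat algebras of finite type (see also \cite[Tag 0ATE]{SP}). After adding an embedded point to such a ring, the non-flat complete intersections are excluded too. For completeness we prove the case of Gabber's result that we use.

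\begin{Example}\label{ex}
By Lech's theorem \cite{Le}, a complete local ring of positive depth containing a field is the completion of a Noetherian local domain. So there is such a domain $A_0$ with $\hat A_0=\mathbf Q[[t,\varepsilon]]/(\varepsilon^2)$. Let $(A,\mm)$ be the trivial extension $A_0\oplus\mathbf Q\sigma$ of $A_0$ by its residue field, and $B=\hat A=\hat A_0\otimes_{A_0}A$. The flat map $A\to B$ has the fibers $\mathbf Q$ and $\mathbf Q((t))[\varepsilon]/(\varepsilon^2)$, so it is lci. We claim that $B$ is not a filtered inductive limit of lci $A$-algebras of finite type, flat or not.

Choose $0\neq x\in A_0$ with $\varepsilon\notin x\hat A_0$. Since $A_0/(x)=\hat A_0/(x)$, we can write $\varepsilon=a+xy$ with $a\in A_0\setminus xA_0$ and $y\in\hat A_0$. Suppose that the map $A[Y]/((a+xY)^2)\to B$, $Y\mapsto y$, factors through an lci $A$-algebra $C$ of finite type.

The localization of $C$ at the preimage of $\mm B$ has the form $R/(\theta)$, with $R$ local and flat over $A$ and $\theta$ a regular sequence. The ideal $\sigma R$ is isomorphic to $R/\mm R$. So $\theta_1$ is a non zero divisor on $R/\mm R$, and $R/(\theta_1)$ is flat over $A$ by \cite[Theorem 22.5]{M}. Repeating this, we see that $R/(\theta)$ is flat over $A$.

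Thus $C/\sigma C$ is flat over $A_0$ near a point of the closed fiber. By the existence of flat quasi-sections \cite[17.16.2, 18.5.11]{EGA}, it maps to a finite free algebra of some rank $e>0$ over the Henselization $A_0^h$. There $a+xY$ is nilpotent, so its trace vanishes in the reduced ring $A_0^h$. Hence $ea+x\Tr(Y)=0$. As $e$ is invertible, we get $a\in xA_0^h\cap A_0=xA_0$, a contradiction.
\end{Example}

The {\em codimension} of a local ring is its embedding dimension minus its dimension.

\begin{Corollary}\label{abs}
A Noetherian ring is locally complete intersection if and only if it is a filtered inductive limit of rings $\mathbf Z[X_1,\ldots,X_n]/(f)$ with $f$ a regular sequence. A local complete intersection $B$ of codimension $c$ is a filtered inductive limit of local complete intersections of codimension $\leq c$, essentially of finite type over $\mathbf Z$.
\end{Corollary}

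\begin{proof}
The first statement is Theorem \ref{main} for $A=\mathbf Z$. For the second, localize each $C_i$ at the preimage of the maximal ideal of $B$, and take a Cohen factorization $C_i\to Q\to\hat B$. The rings $C_i$ and $Q$ have the same codimension, because $Q$ is flat over $C_i$ with regular closed fiber. Factoring $Q$ by a regular sequence does not lower the codimension.
\end{proof}

The case $c=0$ is the main theorem of \cite{P2}.

\section{Appendix: Flat algebras with arbitrary singularities}

The fact that the limit maps are lci gives information also on morphisms which are far from complete intersections.

\begin{Proposition}\label{app}
Let $A$ be quasi-excellent and let $B$ be of finite type over a Noetherian lci $A$-algebra; for instance, $B$ may be any complete Noetherian local $A$-algebra. Then $B$ is a filtered inductive limit of finite type $A$-algebras $C_i$ with $C_i\to B$ lci. If $B$ is flat over $A$, the $C_i$ can be chosen flat over $A$.
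\end{Proposition}

\begin{proof}
Complete local algebras satisfy the hypothesis by Lemma \ref{coh}. In general, after adding variables, we have $B=Q/J$ with $A\to Q$ lci. Let $E=A[Y]/(f_0)\to B$ be given, and lift it to $A[Y]\to Q$. Choose generators $y$ of $J$ which include the images of $f_0$, and a matrix $\rho$ whose rows generate the relations among the $y$. Apply Theorem \ref{main} to the subalgebra of $Q$ generated by $y$, the images of $Y$ and the entries of $\rho$. Its inclusion factors through an lci morphism $D\to Q$ with $D$ of finite type over $A$.

Then $E\to B$ factors through $C=D/(y)$, and $C\otimes_DQ=B$. Moreover $\Tor_1^D(C,Q)=0$, because the relations among the $y$ over $Q$ are generated by relations which hold over $D$.

Let $\qq\supset J$ be a prime of $Q$, and take a Cohen factorization $D_{\qq\cap D}\to R\to\widehat{Q_\qq}=R/(\theta)$ with $\theta$ a regular sequence. Then
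$$\Tor_1^R(R/(y),R/(\theta))\cong\Tor_1^D(C,\widehat{Q_\qq})=0,$$
so $\theta$ is a regular sequence on $R/(y)$. The ring $R/(y)$ gives a Cohen factorization of $C\to B$ at $\qq/J$. Hence $C\to B$ is lci. The last assertion follows from Lemma \ref{shr}.
\end{proof}

\begin{Corollary}
An excellent Henselian local ring $B$ which is flat over a quasi-excellent ring $A$ is a filtered inductive limit of flat $A$-algebras of finite type.
\end{Corollary}

\begin{proof}
Let $E\to B$ be an $A$-morphism with $E$ of finite type. By Proposition \ref{app} the composite $E\to\hat B$ factors through a flat $A$-algebra $C$ of finite type. By Artin approximation for $B$ (see \cite{P1}), a finite system of polynomial equations over $B$ which is solvable in $\hat B$ is solvable in $B$. So there is also an $E$-morphism $C\to B$.
\end{proof}

\begin{Remark}
We do not know whether this corollary holds for every flat Noetherian algebra over a quasi-excellent ring.
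\end{Remark}

\end{document}
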